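\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sub}{Sub}

\begin{document}

\title[Invariant measures and free subgroups]{Groups of diffeomorphisms without invariant measures or free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghys conjectured that a finitely generated group of diffeomorphisms of a closed manifold either preserves a probability measure or contains a non-abelian free subgroup. We show that this alternative fails in class $C^{1+\alpha}$ for every $\alpha<1$. It fails on $\T^2\times S^2$, and on every closed connected manifold of dimension at least six and Euler characteristic zero. The main tool is a Brin--Squier theorem for $C^1$ maps that are affine on a definite proportion of every interval. We also show that every nondegenerate random walk on an infinite countable group has an action on a locally compact space with no nonzero stationary Radon measure, as predicted by Alhalimi, Hutchcroft, Pan, Tamuz and Zheng.
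\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group acting by homeomorphisms on a locally compact Hausdorff space $X$, and let $\mu$ be a finitely supported, nondegenerate probability measure on $\Gamma$.

Stationary measures for such an action exist in great generality. This is classical when $X$ is compact, and Alhalimi, Hutchcroft, Pan, Tamuz and Zheng~\cite{AHPTZ} showed that a nonzero $\mu$-stationary Radon measure exists whenever the action is co-compact. A basic example is an action on $\R$ without a global fixed point~\cite{DKNP}. Invariant measures are much rarer, and a question that goes back to von Neumann is whether their absence is always caused by a non-abelian free subgroup.

On non-compact spaces it is not: even solvable groups can act co-compactly on $\R$ with no invariant Radon measure (see~\cite{KMR} for the general picture). On arbitrary compact spaces it is not either, since there are nonamenable groups without free subgroups~\cite{Olshanskii,Monod}. But for compact spaces of geometric origin the answer is often positive. For projective actions this follows from the Tits alternative~\cite{Tits}. For homeomorphisms of the circle it is a theorem of Margulis~\cite{Margulis} (see also~\cite{Ghys}). It also holds for diffeomorphisms of Cantor subsets of the line~\cite{HM} and for homeomorphisms of regular curves~\cite{SWY}.

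Ghys proposed this dichotomy as the substitute for the Tits alternative in diffeomorphism groups. He conjectured that a finitely generated group of diffeomorphisms of a closed manifold preserves a probability measure or contains a non-abelian free subgroup; see Fisher's survey~\cite{Fisher}. To our knowledge, no counterexample by diffeomorphisms of any class was known. Our main result gives one in every H\"older class below $C^2$.

\begin{maintheorem}\label{thm:ghys}
Let $0<\alpha<1$. Let $M$ be either $\T^2\times S^2$, or a closed connected smooth manifold of dimension at least $6$ and Euler characteristic zero. Then there is a finitely generated group of $C^{1+\alpha}$ diffeomorphisms of $M$ that has no non-abelian free subgroup and preserves no Borel probability measure on $M$.
\end{maintheorem}

The theorem applies, for example, to $\T^6$ and to $S^7$. Multiplying $\T^2\times S^2$ by a circle, we get counterexamples in every dimension at least four. The generators can be taken arbitrarily $C^{1+\alpha}$-close to the identity. The theorem does not settle the conjecture for $C^2$ or $C^\infty$ actions; see Remark~\ref{rem:C2}.

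These actions are assembled from co-compact actions on the line. We fix a smooth flow $\Phi$ on $M$ without periodic orbits, and let the group move each point along its $\Phi$-orbit. Each of these lines carries a stationary Radon measure by~\cite{AHPTZ}, but no invariant one. The difficulty is to exclude free subgroups, which is the purpose of our second result. Denote by $\cG(\Phi)$ the group of $C^1$ diffeomorphisms that move points along $\Phi$ and are \emph{porously affine}: every short orbit segment contains a subsegment of comparable length on which the map is affine. The precise definition is in \S\ref{sec:defs}.

\begin{maintheorem}\label{thm:free}
Let $\Phi$ be a smooth flow without periodic orbits on a closed manifold. If $a,b\in\cG(\Phi)$ have a common fixed point in every minimal set of $\Phi$, then they do not generate a non-abelian free group.
\end{maintheorem}

To deduce Theorem~\ref{thm:ghys} we use a flow whose minimal sets are copies of $\T^2\times S^2$, on which time is reversed by an involution that restricts to the antipodal map of a $2$-sphere. By the Borsuk--Ulam theorem, any \emph{two} maps along the flow that commute with this involution have a common fixed point. A larger finite family of such maps need not have one.

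Theorem~\ref{thm:free} is modeled on the theorem of Brin and Squier~\cite{BS} on piecewise linear groups, whose displacement argument we use at the end of its proof. For piecewise linear maps, and for Monod's piecewise projective ones~\cite{Monod}, the germs at a common fixed point form a metabelian group. The maps we use bend on a Cantor set, which moves as the orbit varies, and we have no such description of their germs. The main new step (Lemma~\ref{lem:germ}) finds a relation among these germs by rescaling.

Groups acting along the orbits of a flow were studied by Deroin~\cite{Deroin} and by Matte Bon and Triestino~\cite{MT}, whose groups $\mathsf{T}(\varphi)$ always contain free subgroups. Reflection symmetries play a related role in the constructions of Nekrashevych~\cite{Nekrashevych} and of Hyde and Lodha~\cite{HL}.

\subsection{Actions without stationary measures}

Without co-compactness, even stationary measures can be absent. Matui and R{\o}rdam~\cite{MR} showed that every infinite group has a locally compact action with no nonzero invariant Radon measure. The stationary analogue is proved in~\cite{AHPTZ} for symmetric walks on virtually nilpotent groups and for simple random walks on free groups, and is predicted there for all infinite groups. We confirm this, with no restriction on the support of $\mu$.

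\begin{maintheorem}\label{thm:stationary}
Let $\mu$ be a nondegenerate probability measure on a countably infinite group $\Gamma$. Then $\Gamma$ acts on a nonempty, second countable, locally compact Hausdorff space on which every $\mu$-stationary Radon measure is zero.
\end{maintheorem}

\subsection{Open questions}

Does Ghys's alternative hold for $C^2$ diffeomorphisms? We do not know this even for groups that preserve every orbit of a flow. We also do not know whether it holds for $C^1$ diffeomorphisms in dimensions two and three, or on even dimensional spheres, which carry no flow without fixed points.

\section{Definitions}\label{sec:defs}

A probability measure $\mu$ on a countable group is \emph{nondegenerate} if the group is generated as a semigroup by the support of $\mu$. We write $\mu^{(n)}$ for its convolution powers. A measure $\lambda$ is $\mu$-\emph{stationary} if $\lambda(E)=\sum_g\mu(g)\lambda(g^{-1}E)$ for every Borel set $E$.

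The support $\supp g$ of a homeomorphism $g$ is the closure of the set of points that it moves. Thus $y\notin\supp g$ if and only if $g$ is the identity near $y$. We write $\Fix(H)$ for the set of points fixed by all elements of $H$, and $[g,h]=ghg^{-1}h^{-1}$.

We use the following standard facts about non-abelian free groups. Two nontrivial commuting elements have a common nontrivial power. A nontrivial normal subgroup is a non-abelian free group. Consequently, the intersection of finitely many nontrivial normal subgroups is nontrivial.

A function on $\R$ is \emph{porously affine}, with constant $\delta>0$, if every interval of length $\ell\le1$ contains an interval of length $\delta\ell$ on which the function is affine. By passing to successive subintervals, one sees that for finitely many porously affine functions the subinterval can be chosen to be the same, with a smaller constant. In the same way, sums of porously affine functions are porously affine, and so are compositions and inverses of porously affine bi-Lipschitz homeomorphisms. The new constants depend only on the old ones and on the Lipschitz constants.

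Let $\xi$ be a smooth vector field on a closed manifold $M$ whose flow $\Phi$ has no periodic orbits (and in particular no fixed points). Given a $C^1$ function $f\colon M\to\R$ with $\xi f>-1$, let
\[
\Phi_f(y)=\Phi_{f(y)}(y).
\]
In the coordinate $t\mapsto\Phi_t(y)$, this map acts on the orbit of $y$ as the increasing bijection $t\mapsto t+f(\Phi_t y)$, which is bi-Lipschitz uniformly in $y$. Its differential is invertible because $1+\xi f\neq0$, so it is a $C^1$ diffeomorphism of $M$. It is a $C^{1+\alpha}$ diffeomorphism if $f$ is of class $C^{1+\alpha}$. The map $g=\Phi_f$ determines $f$, and we write $f=f_g$. We have
\begin{equation}\label{eq:cocycle}
f_{gh}=f_h+f_g\circ h\qquad\text{and}\qquad f_{g^{-1}}=-f_g\circ g^{-1}.
\end{equation}
The fixed points of $g$ are the zeros of $f_g$, and all nonzero powers of $g$ have the same fixed points.

We call $f$ porously affine if the functions $t\mapsto f(\Phi_ty)$ are porously affine with a constant independent of $y$. The group $\cG(\Phi)$ consists of the maps $\Phi_f$ for which $f$ is $C^1$ and porously affine, and $\xi f>-1$.

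\section{Proofs}

We start with Theorem~\ref{thm:free}, from which Theorem~\ref{thm:ghys} is deduced. The proof of Theorem~\ref{thm:stationary} is independent of both.

\subsection{Proof of Theorem~\ref{thm:free}}

The first lemma shows that the faithfulness of an action of a free group can be detected along a single sequence of points. Its proof resembles the Baire category proof that prime ideals of separable $C^*$-algebras are primitive.

\begin{lemma}\label{lem:sequence}
Let $H$ be a countable non-abelian free group of homeomorphisms of a compact metric space $M$. Let $C\subseteq M$ be a closed invariant set that meets the support of every nontrivial element of $H$. Then there is a sequence $(y_n)$ in $M$, converging to a point of $C$, such that every nontrivial element of $H$ has a conjugate that moves $y_n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $\Sub(H)\subset\{0,1\}^H$ be the compact space of subgroups of $H$, on which $H$ acts by conjugation. Call a closed invariant set $\Omega\subseteq\Sub(H)$ \emph{faithful} if for every $w\ne e$ it meets the clopen set $\{L: w\notin L\}$.

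Take the closure of $\{(y,\Stab(y)):y\in M\}$ in $M\times\Sub(H)$, intersect it with $C\times\Sub(H)$, and project to $\Sub(H)$. The resulting set $\Omega_0$ is closed and invariant, and it is faithful by our assumption on $C$. By compactness and Zorn's lemma, it contains a minimal faithful set $\Omega$.

For $w\ne e$, let $\Omega_w$ be the closed invariant set of those $L\in\Omega$ that contain every conjugate of $w$. Suppose that these sets cover $\Omega$. By the Baire category theorem, some $\Omega_w$ has nonempty interior $U$ in $\Omega$. The set $\Omega\setminus U$ is closed and invariant, so by minimality it is not faithful. Hence it is contained in $\Omega_{w'}$ for some $w'\ne e$. The normal closures of $w$ and $w'$ intersect nontrivially, and their intersection is contained in every $L\in\Omega$. This contradicts the faithfulness of $\Omega$.

So some $L\in\Omega$ omits a conjugate of every nontrivial element. Since $L\in\Omega_0$, it is the limit of $\Stab(y_n)$ for a sequence $(y_n)$ that converges to a point of $C$. This sequence is as required.
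\end{proof}

In the rest of this subsection $\Phi$ is as in Theorem~\ref{thm:free}, and $\xi$ is its vector field.

\begin{lemma}\label{lem:germ}
If a non-abelian free group $H\le\cG(\Phi)$ fixes a point $p$, then some nontrivial element of $H$ is the identity on a neighborhood of $p$ in $M$.
\end{lemma}

\begin{proof}
Assume the contrary. The derivative along the flow, $g\mapsto1+\xi f_g(p)$, is a homomorphism from $H$ to an abelian group. Replacing $H$ by a subgroup of its kernel, we may assume that $H$ is freely generated by two elements $a$ and $b$, and that
\[
f_g(p)=\xi f_g(p)=0\qquad\text{for all }g\in H.
\]
Let $y_n\to p$ be given by Lemma~\ref{lem:sequence}, with $C=\{p\}$. We will reach a contradiction by finding $w\neq e$ such that each conjugate of $w$ fixes $y_n$ for all large $n$.

We first rescale. Let $s_n=\max\{|f_a(y_n)|,|f_b(y_n)|\}$. Then $s_n\to0$, and $s_n>0$ for large $n$, since $H$ does not fix $y_n$. In the coordinate $t\mapsto\Phi_{s_nt}(y_n)$, the action of $H$ on the orbit of $y_n$ is
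\[
\rho_n(g)(t)=t+s_n^{-1}f_g(\Phi_{s_nt}y_n).
\]
The derivative of $\rho_n(g)$ is $1+\xi f_g(\Phi_{s_nt}y_n)$, which tends to $1$ locally uniformly. Also, the larger of $|\rho_n(a)(0)|$ and $|\rho_n(b)(0)|$ equals $1$. After passing to a subsequence, there is therefore a nonzero homomorphism $\tau\colon H\to\R$ such that
\begin{equation}\label{eq:limit}
\rho_n(g)(t)\longrightarrow t+\tau(g)\quad\text{locally uniformly, for every }g\in H.
\end{equation}

We now define $w$. The group $N=\ker\tau$ is a non-abelian free group, so there are $c_1,\dots,c_4\in N$ with
\[
c=[[c_1,c_2],[c_3,c_4]]\ne e.
\]
Choose $\delta>0$ such that every orbit segment of length $\ell\le1$ contains a segment of length $\delta\ell$ on which all four $c_i$ are affine. Fix an integer $m\ge8/\delta$ and an element $h\in H$ with $u=\tau(h)>0$. For $0\le j\le m$ let $d_j=h^{-j}ch^j$, and let $N_j$ be the normal closure of $d_j$ \emph{in $N$}. Let $w$ be a nontrivial element of $N_0\cap\dots\cap N_m$.

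Fix $x\in\R$. We claim that for all large $n$,
\begin{equation}\label{eq:trivial}
\rho_n(w)\text{ is the identity on }[x-u/4,\,x+u/4].
\end{equation}
As soon as $s_nmu\le1$, the interval $[x,x+mu]$ contains an interval $I_n$ of length $8u$ on which each $\rho_n(c_i)$ agrees with an affine map. By~\eqref{eq:limit}, the maps $\rho_n(c_i^{\pm1})$ tend to the identity. So for large $n$, when we apply the letters of $[[c_1,c_2],[c_3,c_4]]$ one at a time to a point in the middle half of $I_n$, we never leave $I_n$. The affine group of the line is metabelian, and hence $\rho_n(c)$ is the identity on the middle half of $I_n$.

This middle half has length $4u$, so it contains $[x+(j-1)u,\,x+(j+1)u]$ for some $j=j(n)\in\{0,\dots,m\}$. Applying~\eqref{eq:limit} to $h,\dots,h^m$, we find that for large $n$ the map $\rho_n(d_{j(n)})$ is the identity on $[x-u/2,\,x+u/2]$. For each $j$, fix an expression of $w$ as a product of conjugates of $d_j^{\pm1}$ by elements of $N$. Only finitely many conjugating elements occur, and their images under $\rho_n$ tend to the identity. Using the expression with $j=j(n)$, we obtain~\eqref{eq:trivial}.

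Finally, let $g\in H$ and take $x=\tau(g)$. Since $\rho_n(g)(0)\to x$, it follows from~\eqref{eq:trivial} that $g^{-1}wg$ fixes $y_n$ for all large $n$. This contradicts the choice of $(y_n)$.
\end{proof}

\begin{lemma}\label{lem:fix}
Let $H\le\cG(\Phi)$ be a non-abelian free group. Then the elements of $H$ whose support is disjoint from $\Fix(H)$ form a nontrivial normal subgroup.
\end{lemma}

\begin{proof}
For any $Q\subseteq\Fix(H)$, the elements whose support is disjoint from $Q$ form a normal subgroup $H_Q$. By Lemma~\ref{lem:germ} and compactness, $\Fix(H)$ is the union of finitely many relatively open sets $Q$ for which $H_Q$ is nontrivial. The intersection of these groups is $H_{\Fix(H)}$, which is therefore nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Suppose that $a$ and $b$ generate a non-abelian free group $H_0$. By Lemma~\ref{lem:fix}, there is a free subgroup $H\le H_0$ of rank two such that $\Fix(H)$ contains a neighborhood of $\Fix(H_0)$. The closure of any half-orbit of $\Phi$ contains a minimal set, and hence a point of $\Fix(H_0)$. Thus every half-orbit meets $\Fix(H)$.

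By Lemma~\ref{lem:fix} again, there is a nontrivial $c\in H$ whose support is disjoint from $\Fix(H)$. Let $y_n\to y$ be given by Lemma~\ref{lem:sequence}, applied to $H$ and $C=M$. It suffices to find $w\neq e$ in $H$ whose support is disjoint from an $H$-invariant set $I$ containing $y$. Indeed, each conjugate of $w$ is then the identity near $y$, contrary to the choice of $(y_n)$.

If $y\in\Fix(H)$, take $I=\{y\}$ and $w=c$. Otherwise, let $I$ be the largest open orbit segment that contains $y$ and avoids $\Fix(H)$. It is bounded and $H$-invariant, and its endpoints lie in $\Fix(H)$. So $S=I\cap\supp c$ is a compact subset of the interval $I$. If $S$ is empty, take $w=c$.

Suppose that $S$ is nonempty. Since $H$ has no global fixed point in $I$, the $H$-orbit of $\min S$ accumulates at the right endpoint of $I$. So there is $h\in H$ with $h(\min S)>\max S$. Let $c'=hch^{-1}$. The set $I\cap\supp c'=hS$ is disjoint from $S$. In particular $c$ and $c'$ have different supports, so they have no common nontrivial power, and $w=[c,c']$ is nontrivial.

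Now $S$ is $c$-invariant, and $c'$ is the identity near each of its points. Likewise $hS$ is $c'$-invariant, and $c$ is the identity near each of its points. Near the remaining points of $I$ both maps are the identity. It follows that $w$ is the identity near every point of $I$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ghys}}

Fix $0<\alpha<1$. We begin with a supply of porously affine functions. Let $K\subset[0,1]$ be the self-similar Cantor set made of two copies of itself scaled by $2^{-1/\alpha}<1/2$. Let $\kappa\colon\R\to[0,1]$ be the distribution function of the natural probability measure on $K$. This function is $\alpha$-H\"older. It is locally constant off $K$, and every interval contains an interval of comparable length that avoids $K$. Hence
\[
t\longmapsto\int_{-\infty}^t\big(\kappa(s)-2\kappa(s-1)+\kappa(s-2)\big)\,ds
\]
is a porously affine $C^{1+\alpha}$ function. It vanishes outside $[0,3]$ and is positive at $1$. By an affine change of variable we get, for each $\varepsilon>0$, a porously affine $C^{1+\alpha}$ function $\beta$ with compact support in $(-\varepsilon,\varepsilon)$ and with $\beta(0)\neq0$.

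A \emph{flow box} is the image of an open embedding $\Sigma\times(-\varepsilon,\varepsilon)\to M$ of the form $(z,t)\mapsto\Phi_t(z)$, where $\Sigma$ is a hypersurface transverse to the flow. A \emph{bump} is a function that vanishes outside a flow box and is given inside it by
\[
\Phi_t(z)\longmapsto\varphi(z)\beta(t).
\]
Here $\varphi$ is smooth with compact support in $\Sigma$, and $\beta$ is a porously affine $C^{1+\alpha}$ function with compact support in $(-\varepsilon,\varepsilon)$. The visits of an orbit to $\Sigma$ are at least $2\varepsilon$ apart, so bumps are porously affine $C^{1+\alpha}$ functions on $M$.

Next we construct the flow. Let $Y=\T^2\times S^2$, where $\T^2=\R^2/\Z^2$, and let
\[
\sigma(x,v)=(-x,-v).
\]
This involution of $Y$ has no fixed points. We call a function $f$ on $Y$ \emph{odd} if $f\circ\sigma=-f$. The next lemma is a reversible version of the classical constructions of minimal systems by successive conjugations~\cite{AK,FH,GW}.

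\begin{lemma}\label{lem:minimal}
There is a smooth minimal flow $\Psi$ on $Y$ such that $\sigma\Psi_t=\Psi_{-t}\sigma$ for all $t$.
\end{lemma}

\begin{proof}
Let $\omega=(1,\theta)$, where $\theta$ is a Liouville number, and let $\eta_0$ be the vector field $(\omega,0)$ on $Y$. For a smooth map $R\colon\T^2\to\mathrm{SO}(3)$ with $R(-x)=R(x)$, the diffeomorphism $h_R(x,v)=(x,R(x)v)$ commutes with $\sigma$. Let
\[
\eta_R=(h_R)_*\eta_0,\qquad\text{that is,}\qquad \eta_R(x,v)=\big(\omega,\ \partial_\omega R(x)R(x)^{-1}v\big).
\]
Let $\cV$ be the closure of the set of all $\eta_R$ in the $C^\infty$ topology. This is a Baire space, and $\sigma_*\eta=-\eta$ for every $\eta\in\cV$.

For a nonempty open $U\subseteq Y$, let $\cV_U$ be the set of $\eta\in\cV$ all of whose orbits meet $U$. It is open, by the compactness of $Y$. It suffices to show that it is dense, since we can then intersect over a countable base. The homeomorphism $(h_R)_*$ of $\cV$ sends $\cV_U$ to $\cV_{h_RU}$, so it is enough to show that $\eta_0$ lies in the closure of every $\cV_U$. We may assume that $U=U_1\times U_2$ is a product.

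Finitely many rotated copies of $U_2$ cover $S^2$. So there is a smooth path $\gamma\colon[-1,1]\to\mathrm{SO}(3)$ such that for every $v\in S^2$ some $\gamma(s)v$ lies in $U_2$. For $k\in\Z^2$ let $R_k(x)=\gamma(\cos2\pi\langle k,x\rangle)$. The orbit closures of $\eta_{R_k}$ are the tori $\{(x,R_k(x)v):x\in\T^2\}$. If $|k|$ is large, then $\cos2\pi\langle k,x\rangle$ takes every value in $[-1,1]$ on $U_1$. Each of these tori then meets $U$, and so $\eta_{R_k}\in\cV_U$.

Finally, the $C^r$ distance between $\eta_{R_k}$ and $\eta_0$ is $O_r(|k|^r|\langle k,\omega\rangle|)$. Since $\theta$ is Liouville, there is a sequence $k\to\infty$ along which this tends to zero for every $r$.
\end{proof}

To pass from $Y$ to other manifolds we use Wilson's plugs~\cite{Wilson}, with $Y$ in place of a torus.

\begin{lemma}\label{lem:plug}
Let $M$ be as in Theorem~\ref{thm:ghys}. There is a smooth flow $\Phi$ on $M$, and an identification of each of its minimal sets with $Y$, such that:
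\begin{enumerate}
\item[(i)] On each minimal set, $\Phi$ is either $\Psi$ or its time reversal.
\item[(ii)] For every $y\in M$ there is a function $f$ with $f(y)\ne0$ that is odd on every minimal set, and is a sum of at most two bumps with disjoint flow boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M=Y$, take $\Phi=\Psi$. Given $y$, choose a bump $b$ with $b(y)\neq0$ whose flow box is disjoint from its image under $\sigma$. Then $b\circ\sigma$ is also a bump, and $f=b-b\circ\sigma$ satisfies (ii).

Suppose now that $n=\dim M\ge6$. Since the Euler characteristic vanishes, $M$ has a nowhere vanishing smooth vector field $\xi_0$. We claim that there are finitely many disjoint closed transverse discs $\Delta_i$ whose union meets every forward orbit of $\xi_0$. Without disjointness, this follows from compactness. We then treat the discs one at a time. Each point of the current disc has a small disc around it that avoids all previously placed discs when it is flowed for any time in some open interval of small times. Cover the current disc by finitely many of these small discs, and flow them for distinct times. This proves the claim.

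After multiplying $\xi_0$ by a constant, we get disjoint flow boxes $\R^{n-1}\times(-3,3)$ in which $\xi_0$ is the vertical field $\partial_s$, and in which $\Delta_i$ is the unit ball at height $0$. We modify $\xi_0$ in the same way in each box.

The manifold $S^2\times\R$ embeds in $\R^3$, and $S^1\times\R$ embeds in $\R^2$. Hence $Y\times\R$ embeds in $\R^5$, and $Y\times\R^{n-5}$ embeds as an open subset of $\R^{n-1}$. Let $D$ be the closed unit ball of $\R^{n-5}$. Composing with an affine map, we may assume that $Y\times D$ contains the unit ball of $\R^{n-1}$. On $Y\times\R^{n-5}\times(-3,3)$, with coordinates $(q,d,s)$, replace $\xi_0$ by
\[
\xi=A(d,s)\,\eta+B(d,s)\,\partial_s,
\]
where $\eta$ generates $\Psi$. We choose the smooth functions $A$ and $B$ so that:
\begin{itemize}
\item $A$ and $1-B$ have compact support;
\item $A$ is odd in $s$, and $A=1$ near $D\times\{-1\}$;
\item $B$ is even in $s$, is nonnegative, and vanishes exactly on $D\times\{\pm1\}$.
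\end{itemize}
Let $\Phi$ be the flow of $\xi$.

In the modified region, $d$ is constant along orbits. An orbit that enters it from the bottom with $d\notin D$ leaves at the top with the same coordinates $(q,d)$, because $\int_{-3}^3A/B\,ds=0$. An orbit that enters with $d\in D$ never leaves. By the choice of the discs $\Delta_i$, every forward orbit therefore ends up staying in one box. There $s$ is nondecreasing, so the orbit approaches a set $Y\times\{d\}\times\{-1\}$ or $Y\times\{d\}\times\{1\}$ with $d\in D$. These are thus exactly the minimal sets, which proves (i).

The union of the minimal sets is compact. For $y$ outside it, a bump supported outside it satisfies (ii). Suppose that $y=(q,d,-1)$ with $d\in D$; the case of height $1$ is symmetric. Choose a small open neighborhood $V$ of $D\times\{-1\}$ and a small $\varepsilon>0$, so that orbits starting in $Y\times V$ stay in $\{A=1,\ s<0\}$ for $|t|<\varepsilon$. There the projection to $Y$ carries $\Phi$ to $\Psi$. So a flow box $\Sigma\times(-\varepsilon,\varepsilon)$ for $\Psi$ gives a flow box $(\Sigma\times V)\times(-\varepsilon,\varepsilon)$ for $\Phi$, and disjoint boxes give disjoint boxes.

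Let $\psi$ be smooth, compactly supported in $V$, and equal to $1$ on $D\times\{-1\}$. Replacing $\varphi$ by $\varphi\psi$ turns a bump on $Y$ into a bump on $M$. The new bump equals the old one on each minimal set in $Y\times D\times\{-1\}$, and vanishes on all other minimal sets. Applying this to the bumps $b$ and $-b\circ\sigma$ of the first paragraph, chosen with $b(q)\ne0$ and with $\varepsilon$ small, we obtain (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghys}]
Let $\Phi$ be given by Lemma~\ref{lem:plug}. By (i) it has no periodic orbits. By compactness, there are functions $f_1,\dots,f_k$ as in (ii) with no common zero. Multiplying them by a small positive constant, we may assume that $\xi f_i>-1$. Then $g_i=\Phi_{f_i}$ is a $C^{1+\alpha}$ diffeomorphism in $\cG(\Phi)$, as close to the identity as we wish. Let $\Gamma$ be generated by $g_1,\dots,g_k$.

Each $f_i$ vanishes outside its flow boxes and near their ends, and so has a zero on every half-orbit. Hence for every $y$ the sequence $(g_i^my)_{m\ge0}$ moves monotonically in a bounded orbit segment, and converges to a fixed point of $g_i$. Thus the only recurrent points of $g_i$ are its fixed points. By Poincar\'e recurrence, a $\Gamma$-invariant probability measure would give full mass to the zero set of every $f_i$. These sets have empty intersection, so there is no such measure.

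Consider a minimal set, identified with $Y$. On it each $f_i$ is odd and $\sigma$ reverses the flow, so each $g_i$ commutes with $\sigma$. By~\eqref{eq:cocycle}, $f_g$ is odd on $Y$ for every $g\in\Gamma$. Given $a,b\in\Gamma$, the map
\[
S^2\to\R^2,\qquad v\longmapsto\big(f_a(0,v),\,f_b(0,v)\big)
\]
is therefore continuous and changes sign under $v\mapsto-v$. By the Borsuk--Ulam theorem it has a zero. So $a$ and $b$ have a common fixed point in every minimal set, and by Theorem~\ref{thm:free} they do not generate a non-abelian free group.
\end{proof}

\begin{remark}\label{rem:C2}
The restriction $\alpha<1$ is inherent in this construction. A porously affine $C^2$ function on $\R$ has vanishing second derivative on a dense set, and so is affine. Thus if $g\in\cG(\Phi)$ and $f_g$ is $C^2$, then $f_g$, being bounded, is constant along orbits. Any two such maps commute.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:stationary}}

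As in~\cite{MR,AHPTZ}, the space is an open subset of a Stone space, determined by an increasing sequence of subsets of $\Gamma$. The new point is the choice of these subsets.

Let $p(g)=\sup_{n\ge0}\mu^{(n)}(g)$, and write $p(F)=\sum_{g\in F}p(g)$. Then $p>0$ and $p(gh)\ge p(g)p(h)$. A $\mu$-stationary measure $\nu$ is also $\mu^{(n)}$-stationary, and so
\begin{equation}\label{eq:harnack}
p(g)\,\nu(E)\le\nu(gE)\le\nu(E)/p(g^{-1})
\end{equation}
for all $g$ and $E$.

We have $p(\Gamma)=\infty$. Otherwise, by dominated convergence, the Ces\`aro averages of the $\mu^{(n)}$ would accumulate at a $\mu$-stationary probability measure on $\Gamma$. Its atoms of largest mass would form a finite nonempty set invariant under left translations, which is impossible.

For a finite nonempty $F\subset\Gamma$, call $S\subseteq\Gamma$ \emph{$F$-separated} if the sets $gS$, $g\in F$, are pairwise disjoint. Equivalently, $x'\notin F^{-1}Fx$ for distinct $x,x'\in S$. Call $B\subseteq\Gamma$ \emph{sparse} if for every $\varepsilon>0$ it is a finite union of sets $T_i$, where $T_i$ is $F_i$-separated and $\sum_i1/p(F_i)<\varepsilon$.

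The set $\{e\}$ is sparse, since $p(\Gamma)=\infty$. Subsets and finite unions of sparse sets are sparse. So are left translates: if $S$ is $F$-separated then $hS$ is $Fh^{-1}$-separated, and $p(Fh^{-1})\ge p(F)p(h^{-1})$.

\begin{lemma}\label{lem:sparse}
For every sparse $B$ there are a sparse $B'\supseteq B$ and a countable family $\mathcal{C}$ of subsets of $\Gamma$, including $B$ and $B'$, with the following property. Let $\nu$ be a finitely additive $[0,\infty]$-valued measure that satisfies~\eqref{eq:harnack}, defined on a left-invariant algebra containing $\mathcal{C}$. If $\nu(B')<\infty$ then $\nu(B)=0$.
\end{lemma}

\begin{proof}
We let $\mathcal{C}$ consist of the countably many sets chosen below. None of the choices depends on $\nu$, and we may assume that $\nu(B)<\infty$. Given $\varepsilon>0$, write $B=\bigcup_iT_i$ as in the definition of sparseness, and let $L=\bigcup_iF_i$. Then~\eqref{eq:harnack} gives
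\begin{equation}\label{eq:expand}
\nu(B)\le\sum_i\frac{\nu(F_iT_i)}{p(F_i)}\le\varepsilon\,\nu(LB).
\end{equation}

Choose finite nonempty sets $W_1\subseteq W_2\subseteq\cdots$ with $p(W_k)\to\infty$. Let $E_k=W_k^{-1}W_k$ and $a_k=\sum_{g\in E_k}1/p(g^{-1})$. We define sets $S_1,S_2,\dots$ inductively, each contained in finitely many left translates of $B$.

Given $S_1,\dots,S_{k-1}$, let $R_k=E_k(S_1\cup\dots\cup S_{k-1})$. By~\eqref{eq:harnack}, we have $\nu(R_k)\le b_k\nu(B)$ for a constant $b_k$ independent of $\nu$. By~\eqref{eq:expand}, there is a finite set $L_k$ with $\nu(L_kB)\ge(b_k+ka_k)\nu(B)$. Let $S_k$ be a maximal $W_k$-separated subset of $L_kB\setminus R_k$. By maximality $L_kB\subseteq R_k\cup E_kS_k$, and hence
\[
(b_k+ka_k)\,\nu(B)\le b_k\,\nu(B)+a_k\,\nu(S_k).
\]
Thus $\nu(S_k)\ge k\,\nu(B)$.

Let $B'=B\cup\bigcup_kS_k$. If $\nu(B')<\infty$, the last inequality forces $\nu(B)=0$. To see that $B'$ is sparse, fix $j$. The set $\bigcup_{k\ge j}S_k$ is $W_j$-separated, because each $S_k$ is $W_k$-separated and avoids $R_k$. The rest of $B'$ lies in finitely many translates of $B$, and so is sparse. Since $p(W_j)\to\infty$, it follows that $B'$ is sparse.
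\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Let $B_1=\{e\}$, and let $B_{n+1}=B_n'$ and $\mathcal{C}_n$ be obtained from $B_n$ by Lemma~\ref{lem:sparse}. Let $\mathcal{A}$ be the countable left-invariant algebra generated by all the $\mathcal{C}_n$. Its Stone space is a compact metrizable $\Gamma$-space, in which each $E\in\mathcal{A}$ corresponds to a compact open set $\widehat E$. The set
\[
X=\bigcup_{n\ge1}\bigcup_{g\in\Gamma}g\widehat{B_n}
\]
is nonempty, open and invariant. In particular it is locally compact, Hausdorff and second countable.

Let $\lambda$ be a $\mu$-stationary Radon measure on $X$, and define $\nu(E)=\lambda(\widehat E\cap X)$ for $E\in\mathcal{A}$. Then $\nu$ satisfies~\eqref{eq:harnack}, and $\nu(B_{n+1})<\infty$ because $\widehat{B_{n+1}}$ is a compact subset of $X$. Lemma~\ref{lem:sparse} gives $\nu(B_n)=0$ for every $n$. By~\eqref{eq:harnack}, each $g\widehat{B_n}$ is then $\lambda$-null, and so $\lambda=0$.
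\end{proof}

\end{document}
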